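# Equilibrium correlations of the lattice nonlinear Schrödinger equation for all kinetic times in dimensions d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lukkarinen and Spohn proved that the equilibrium covariance of the weakly nonlinear lattice Schrödinger equation follows kinetic theory for short kinetic times in dimensions $d\ge4$. We prove this for all kinetic times, with a rate and uniformly in the wave number. Our hypotheses are weaker and include nearest neighbour hopping in $d=3$. On the same time range we derive the linearized wave kinetic equation for the equilibrium fluctuations of the wave spectrum.

## 1. Results

### Setting

Give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ its normalized measure, and let $\omega:\mathbb T^d\to\mathbb R$ be smooth and even. Fix $\beta>0$ and $\mu<\min\omega$, and put $W=1/(\beta(\omega-\mu))$. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with dual $\Lambda^*\subset\mathbb T^d$ and $\hat\psi(k)=\sum_xe^{-ik\cdot x}\psi(x)$. Functions on $\mathbb T^d$ also denote Fourier multipliers. We study
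$$i\partial_t\psi_t=\omega\psi_t+\lambda|\psi_t|^2\psi_t,\qquad\lambda>0,$$
where $\psi_0$ has the invariant Gibbs law
$$\mathbb P\propto e^{-\mathcal H}d\psi,\qquad\mathcal H=\langle\psi,W^{-1}\psi\rangle+\tfrac{\beta\lambda}2\sum_x|\psi(x)|^4 .$$
Set $R_0=2\mathbb E|\psi_0(0)|^2$ and
$$C_L(t,k)=|\Lambda|^{-1}\mathbb E\big[\overline{\hat\psi_0(k)}\,\hat\psi_t(k)\big],\qquad Q_t(\varphi)=|\Lambda|^{-1/2}\big(\langle\psi_t,\varphi\psi_t\rangle-\mathbb E\langle\psi_0,\varphi\psi_0\rangle\big).$$
Let $k_4=k_1+k_2-k_3$, let a subscript $i$ denote evaluation at $k_i$, and put $\Delta=\omega_1+\omega_2-\omega_3-\omega_4$. Define
$$\Gamma(k_1)=2\int_0^\infty ds\int dk_2\,dk_3\,e^{is\Delta}(W_2W_3+W_2W_4-W_3W_4),$$
$$\mathcal C\varphi(k_1)=\frac2{W_1}\int_{\mathbb R}ds\int dk_2\,dk_3\,e^{is\Delta}W_2W_3W_4(\varphi_1+\varphi_2-\varphi_3-\varphi_4).$$
Substituting $W+W^2\varphi$ in the wave kinetic equation of [1, §2.3] and linearizing gives $\partial_\tau\varphi=-\mathcal C\varphi$.

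### Previous results

Lukkarinen and Spohn [1, Theorem 2.4] proved that there is $t_0>0$ such that, for $t=\tau\lambda^{-2}$ with $|\tau|<t_0$,
$$e^{it(\omega+\lambda R_0)}C_L(t,\cdot)\longrightarrow We^{-|\tau|\operatorname{Re}\Gamma-i\tau\operatorname{Im}\Gamma}$$
weakly in $k$, as $L\to\infty$ and then $\lambda\to0$. They assume $d\ge4$, four conditions (DR1)–(DR4) on $\omega$, and cumulant bounds on $\mathbb P$ (see [2]). Their Remarks 2.3 and 2.5 leave open $d=3$ and long kinetic times.

To my knowledge this is still the best result for this model. Its recent fermionic analogue [3] is also limited to $d\ge4$ and short times, and the lattice results of [4] concern a truncated hierarchy. Deng and Hani [5] derived the nonlinear wave kinetic equation over its whole lifespan. Their setting is different: the continuum equation with Gaussian data, in a box whose size is tied to the coupling.

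That the linearized kinetic equation governs current correlations in weakly anharmonic lattices is a standard prediction [6]. Related theorems are known for three-wave systems with noise [7] and, for long times, for hard spheres [8].

### New results

Let $p_t(x)=\int e^{ik\cdot x-it\omega(k)}dk$. We assume only the following.

**(D1)** For some $\delta>0$, $\ \|p_t\|_{\ell^3(\mathbb Z^d)}^3\le C(1+|t|)^{-1-\delta}$.

**(D2)** For some $\rho\in(2,\infty)$ and both signs, $\ \big\|\int e^{it(\omega(k)\pm\omega(q-k))}dk\big\|_{L^\rho(dq)}\le C(1+|t|)^{-1}$.

Both follow from the hypotheses of [1]. Indeed, (D1) is (DR2). Condition (DR3) bounds the integral in (D2) by $C(1+|t|)^{-1}/\operatorname{dist}(q,M)$, where $M$ is a finite union of closed curves. For $d\ge4$ this gives (D2) with any $\rho<3$.

Both also hold for $\omega(k)=\text{const}-\sum_j\cos k^j$ in every dimension $d\ge3$. The integral in (D2) then has modulus $\prod_j|J_0(2ts_j)|$, where $s_j=\cos(q^j/2)$ or $\sin(q^j/2)$, and $|J_0(x)|\le C(1+|x|)^{-1/2}$. It is therefore at most $C|t|^{-1}|s_1s_2s_3|^{-1/3}$, which gives (D2) for $\rho<3$. In one dimension, Plancherel's identity and the same bound give $\|p_t\|_4^4\le C\log(2+|t|)/(1+|t|)$. Since $\|p_t\|_3^3\le\|p_t\|_2\|p_t\|_4^2$ and $p_t$ factorizes over coordinates, (D1) follows for $d\ge3$.

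Write $\nu=\log(1/\lambda)$.

**Theorem 1.** Assume (D1) and (D2). For each $\theta\in(0,1)$ there are $c_\theta,\lambda_\theta>0$ such that, for $\lambda<\lambda_\theta$ and $T_\lambda=c_\theta\lambda^{-2}\log\log(1/\lambda)$,
$$\limsup_{L\to\infty}\ \sup_{|t|\le T_\lambda}\ \max_{k\in\Lambda^*}\Big|e^{it(\omega(k)+\lambda R_0)}C_L(t,k)-W(k)e^{-\lambda^2(|t|\operatorname{Re}\Gamma(k)+it\operatorname{Im}\Gamma(k))}\Big|\le e^{-\nu^\theta}.$$

In particular, the theorem of [1] holds with $t_0=\infty$. It needs neither the crossing bounds (DR4) nor the cumulant assumption, and it holds for the nearest neighbour model in $d=3$.

**Theorem 2.** Under the same conditions, for smooth real $\varphi,\varphi'$,
$$\limsup_{L\to\infty}\ \sup_{0\le t\le T_\lambda}\Big|\mathbb E[Q_0(\varphi')Q_t(\varphi)]-\int W^2\varphi'\,e^{-\lambda^2t\mathcal C}\varphi\,dk\Big|\le C_{\varphi,\varphi'}\,e^{-\nu^\theta}.$$

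The choice $\varphi=\varphi'=\partial\omega/\partial k^1$ gives the kinetic limit of the particle current autocorrelation. We do not treat the nearest neighbour model in $d=2$, or data far from equilibrium.

### Method

The flow acts isometrically on $L^2(\mathbb P)$, so it suffices to construct an approximate solution of the evolution equation for observables. We build one from Wick polynomials of $\mathbb P$. Its coefficients describe damped waves that branch into three.

The main estimate, Proposition 9, says that merging three waves reproduces the damping, up to a power of $\lambda$. It also shows that the squared norms of the coefficients obey the inequalities of a birth process with linear rates. Such a process has exponential tails at every time. This replaces the convergence of a perturbation series, and removes the restriction to short times.

Several tools are borrowed. From [1] we take the use of stationarity, a cutoff on pair momenta, and the $\ell^3$ estimate with shifted times. Wick polynomials of non-Gaussian measures were applied to this equation in [9]. The extra damping at high degree is the soft form [11] of the partial time integration of Erdős and Yau [10]. Iterating a Poincaré-type inequality is a standard device; compare [13].

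Throughout, $\lambda$ is small and $L\ge L_0(\lambda)$. The constants $C,c>0$ depend only on $\omega,\beta,\mu$.

## 2. Oscillatory integrals

A *wave* is a pair $\xi=(k,\sigma)$ with $\sigma=\pm1$. Waves are added componentwise. For a function of three waves, $M_\xi$ denotes the sum over the three sign patterns with $\sigma_1+\sigma_2+\sigma_3=\sigma$ of the average over $k_1+k_2+k_3=k$, $k_i\in\Lambda^*$. We write $M_\xi^\infty$ when $k_i\in\mathbb T^d$. Put
$$\Omega=\sum_{i=1}^3\sigma_i\omega(k_i)-\sigma\omega(k),\qquad\gamma=\min(\delta/2,1/4).$$

Let $\mathcal A$ be the space of functions
$$a(k)=\int_{\mathbb R\times\mathbb Z^d}e^{iu\omega(k)+iy\cdot k}\,d\mathfrak m(u,y),\qquad\|a\|_{\mathcal A}=\inf_{\mathfrak m}\int(1+|u|)^\gamma d|\mathfrak m|<\infty .$$
It is a quotient of a weighted measure algebra, hence a Banach algebra. It contains the smooth functions, its elements are continuous, and $\|a\|_\infty\le\|a\|_{\mathcal A}$. The norm is invariant under $k\mapsto-k$. For a function of $\xi$ we take the larger of the two norms.

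For smooth $V(\xi_1,\xi_2,\xi_3)$ and $a_0,\dots,a_3\in\mathcal A$, set
$$K_s[a](\xi)=a_0(\xi)\,M^\infty_\xi\Big[V\prod_{i=1}^3a_i(\xi_i)e^{-is\sigma_i\omega(k_i)}\Big].$$

**Lemma 1.** We have
$$\int_{\mathbb R}(1+|s|)^\gamma\|K_s[a]\|_\infty ds+\Big\|\int_0^{\pm\infty}e^{is\sigma\omega}K_s[a]\,ds\Big\|_{\mathcal A}\le C_V\prod_{i=0}^3\|a_i\|_{\mathcal A}.$$

*Proof.* We may take $a_0=1$ and fix the signs. Expanding $V$ in a Fourier series and using the definition of $\mathcal A$, we reduce to $V=1$ and $a_i=e^{iu_i\omega+iy_i\cdot k}$. The Fourier coefficients of $K_s$ are then products of translates of the $p_{\sigma_is-u_i}$. Their $\ell^1$ norm is at most $\prod_i\|p_{\sigma_is-u_i}\|_3$. So both quantities are bounded by
$$\int(1+|s|)^\gamma\prod_i\|p_{\sigma_is-u_i}\|_3\,ds\le\prod_i(1+|u_i|)^{\gamma/3}\int(1+|s|)^\gamma\|p_s\|_3^3\,ds,$$
where we used Hölder's inequality in $s$. The last integral is finite by (D1). ∎

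Thus $\Gamma\in\mathcal A$, and $\mathcal C$ is bounded on $\mathcal A$. Define
$$\Gamma_V(\xi)=-2i\sigma\int_0^\infty M^\infty_\xi[Ve^{-is\Omega}]\,ds,\qquad V^*=\frac{i\sigma W_1W_2W_3}{3W(k)},$$
$$V^-=-\frac i3\,W_1W_2W_3\sum_{j=1}^3\frac{\sigma_j}{W_j}=-V^*-\frac{i\beta}3\,W_1W_2W_3\,\Omega .\tag{1}$$
Put $\Gamma(\xi)=-\Gamma_{V^-}(\xi)$. Writing out the sign patterns gives $\Gamma(k,+)=\Gamma(k)$ and $\Gamma(k,-)=\overline{\Gamma(k)}$. Since $\Omega e^{-is\Omega}=i\partial_se^{-is\Omega}$, the difference $\Gamma-\Gamma_{V^*}=-\frac{2i\sigma\beta}3M^\infty_\xi[W_1W_2W_3]$ is imaginary. Hence
$$\operatorname{Re}\Gamma=\operatorname{Re}\Gamma_{V^*}\ge0.\tag{2}$$
The inequality follows by inserting $e^{-us}$ in the integral for $\Gamma_{V^*}$ and letting $u\downarrow0$.

Fix
$$C_0=\max(1,\|\Gamma\|_{\mathcal A},\|\mathcal C\|_{\mathcal A\to\mathcal A}),\qquad\eta=64C_0\lambda^2 .$$

**Lemma 2.** Suppose $a_i^x=\sum_{p\ge0}a_{i,p}x^p/p!$ with $\|a_{i,p}\|_{\mathcal A}\le(2C_0)^p$, for $i=0,\dots,3$. Then
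$$\int_0^\infty e^{-\eta s/4}\big\|K_s[a^{\lambda^2s}]-K_s[a^0]\big\|_\infty ds\le C_V\lambda^{2\gamma}.$$

*Proof.* Expand the four series. For $p\ge1$ and $y\ge0$ we have $e^{-y}y^p/p!\le\min(1,y)\le y^\gamma$. Therefore
$$e^{-\eta s/4}(\lambda^2s)^p/p!\le(16C_0)^{-p}(\eta s)^\gamma .$$
By Lemma 1 and the multinomial theorem, the terms of total order $p$ contribute at most $C_V\eta^\gamma(8C_0)^p(16C_0)^{-p}$. Sum over $p\ge1$. ∎

For $q\in\Lambda^*$ define
$$B(q)=\max_\pm\ \sup_{\alpha\in\mathbb R}\ \frac1{|\Lambda|}\sum_{k\in\Lambda^*}\frac1{\eta+|\alpha-\omega(k)\pm\omega(q-k)|}.$$
We give $\Lambda^*$ the uniform probability measure.

**Lemma 3.** (a) $\sup_{\alpha,\xi}M_\xi[(\eta+|\alpha-\Omega|)^{-1}]\le C\nu$. (b) $\|B\|_{L^\rho(\Lambda^*)}\le C\nu^2$.

*Proof.* If $L\ge1/\eta$, moving momenta by $O(1/L)$ changes the summands by bounded factors. So we may replace sums by integrals. For a real function $\phi$ on a probability space, comparison with the Fejér kernel shows that $\{|\phi-\alpha|\le u\}$ has measure at most $Cu\int_{|s|\le1/u}|\int e^{is\phi}|\,ds$. Summing over dyadic $u\in[\eta,2]$ gives
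$$\int\frac1{\eta+|\alpha-\phi|}\le1+C\nu\int_{|s|\le1/\eta}\Big|\int e^{is\phi}\Big|\,ds .$$
Now (a) follows from Lemma 1, and (b) from (D2) and Minkowski's inequality. ∎

Let $\epsilon=(\rho-2)/(\rho+2)$. Call $q$ *good* if $B(q)\le\lambda^{\epsilon-1}$, and *bad* otherwise. By Chebyshev's inequality,
$$\text{the bad set has measure at most }C\nu^{2\rho}\lambda^{2+2\epsilon}.\tag{3}$$

## 3. Wick polynomials of the Gibbs measure

For $a=(x,\sigma)$, let $\psi_a$ be $\psi(x)$ if $\sigma=+1$ and $\overline{\psi(x)}$ if $\sigma=-1$. Let $\partial_a$ be the corresponding Wirtinger derivative, and put $\Phi_a=|\psi(x)|^2\psi_a$. The flow $\psi_0\mapsto e^{i\lambda R_0t}\psi_t$ preserves $\mathbb P$. It induces isometries $U_t$ of $L^2(\mathbb P)$ with generator
$$\mathcal L=-i\sum_b\sigma_b\big((\omega\psi)_b+\lambda\Phi_b-\lambda R_0\psi_b\big)\partial_b .$$

A *tensor of degree $n$* is a function on $(\Lambda\times\{\pm1\})^n$, and $\|\cdot\|$ is its $\ell^2$ norm. For a polynomial $F$ put $F^{(n)}=\mathbb E\nabla^nF$. The map $F\mapsto(F^{(n)})_{n\ge0}$ is triangular with respect to degree, so it is a bijection onto the finite sequences of symmetric tensors. Let $I$ be its inverse. For $f$ of degree $n\ge1$, the Wick polynomial $I(f)$ has degree at most $n$ and mean zero, and $\partial_aI(f)=I(f(a,\cdot))$.

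**Lemma 4.** Every polynomial satisfies $\|F\|_{L^2}^2\le\sum_nC^n\|F^{(n)}\|^2$. If $f$ has degree $n$, then $\|\nabla^pI(f)\|_{L^2}\le C^n\|f\|$ for all $p\ge0$. Also $\mathbb E|\psi(x)|^p\le C_p$.

*Proof.* The quartic term of $\mathcal H$ is convex, so $\operatorname{Hess}\mathcal H\ge c$ uniformly in $L$ and $\lambda$. The Brascamp–Lieb inequality [12] gives $\mathbb E|F|^2\le|\mathbb EF|^2+C\,\mathbb E|\nabla F|^2$. Iterating proves the first two claims. For the third, apply the inequality to $\psi(x)$, which has mean zero, and then inductively to powers of $|\psi(x)|$. ∎

We use two identities. Let $D_{(x,\sigma)}=\sum_yW_{xy}\partial_{(y,-\sigma)}$, where $W_{xy}$ is the kernel of the multiplier $W$. This kernel depends only on $x-y$ and is summable uniformly in $L$. Integration by parts gives
$$\mathbb E[\psi_aG]=\mathbb E[D_aG]-\beta\lambda\,\mathbb E[(W\Phi)_aG].\tag{4}$$

Next, let $\mathcal M$ be the sum of $\sum_bw_b\partial_b$ and a constant coefficient operator. Suppose that $\mathbb E\mathcal MG=0$ for all polynomials $G$. Writing $\partial_S=\prod_{j\in S}\partial_{a_j}$, the Leibniz rule gives
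$$(\mathcal MF)^{(p)}(a_1,\dots,a_p)=\sum_{\emptyset\ne S\subset\{1,\dots,p\}}\ \sum_b\mathbb E\big[\partial_Sw_b\ \partial_b\partial_{S^c}F\big].\tag{5}$$

For tensors of degree $n$ let $\langle g,f\rangle_W=\frac1{n!}\langle g,W^{\otimes n}f\rangle$. Different degrees are declared orthogonal.

**Lemma 5.** For symmetric $f,g$ of degrees at most $n$,
$$\big|\mathbb E[\overline{I(g)}I(f)]-\langle g,f\rangle_W\big|\le C^n\lambda\|f\|\|g\| .$$

*Proof.* Let $\mathcal D=\sum_a(\psi_a+\beta\lambda(W\Phi)_a-D_a)\partial_a$. By (4),
$$\mathbb E[\bar G\,\mathcal DF]=\mathbb E\langle\nabla G,W\nabla F\rangle .$$
So $\mathcal D$ is symmetric and (5) applies to it.

Let $F=I(f)$ with $f$ of degree $n$. The part $\sum\psi_a\partial_a$ contributes $pF^{(p)}$ to (5). The nonlinear part is $\beta\lambda\sum_b\Phi_b(W\partial)_b$. Here $\partial_S\Phi_b$ vanishes unless $|S|\le3$ and all sites involved coincide. By Cauchy–Schwarz and Lemma 4, this part contributes tensors of norm at most $C^n\lambda\|f\|$. Thus
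$$\|\mathcal DI(f)-nI(f)\|_{L^2}\le C^n\lambda\|f\| .$$
If the degrees differ, the claim follows from the symmetry of $\mathcal D$. If both equal $n\ge1$, then
$$n\,\mathbb E[\overline{I(g)}I(f)]=\sum_a\mathbb E\Big[\overline{I\big((W^{1/2}g)(a,\cdot)\big)}\,I\big((W^{1/2}f)(a,\cdot)\big)\Big]+O(C^n\lambda\|f\|\|g\|),$$
where $W^{1/2}$ acts on the first variable. Induction on $n$ finishes the proof. ∎

We identify a tensor with its Fourier transform, taken with the factors $e^{i\sum k_j\cdot x_j}$. This is a function of waves $\boldsymbol\xi=(\xi_1,\dots,\xi_n)$. Put
$$E(\boldsymbol\xi)=\sum_j\sigma_j\omega(k_j),\qquad\xi_S=(k_S,\sigma_S)=\sum_{j\in S}\xi_j .$$
The following operators change the degree by $+2$, $0$ and $-2$:
$$A^+f(\boldsymbol\xi)=-2i\sum_{|S|=3}\mathbf 1(|\sigma_S|=1)\,\sigma_S\,f\big(\xi_S,(\xi_j)_{j\notin S}\big),$$
$$A^0f(\boldsymbol\xi)=-2i\sum_{|S|=2}\frac1{|\Lambda|}\sum_{\xi_1'+\xi_2'=\xi_S}\sigma_1'W(k_2')\,f\big(\xi_1',\xi_2',(\xi_j)_{j\notin S}\big),$$
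$$A_Vf(\boldsymbol\xi)=\sum_jM_{\xi_j}\big[Vf(\cdot,\cdot,\cdot,(\xi_i)_{i\ne j})\big].$$
Write $A^-=A_{V^-}$ and $A^*=A_{V^*}$. Since $\binom{n+2}3/(n+2)!=n/(6\,n!)$, symmetric tensors satisfy
$$\langle A^+f,g\rangle_W=\langle f,A^*g\rangle_W.\tag{6}$$
Let $\Pi_y$ be multiplication by $\mathbf 1(x_1-x_2=y)$ in position space, with $\Pi_y=0$ in degree one.

**Lemma 6.** There is a probability vector $(w_y)_{y\in\Lambda}$ such that, for all symmetric $f$ of degree $n\ge1$,
$$\mathcal LI(f)=I\big(-iEf+\lambda(A^++A^0+A^-)f\big)+\mathcal Rf,$$
$$\|\mathcal Rf\|_{L^2}\le C^n\Big(\lambda^2\sum_yw_y\|\Pi_yf\|+\lambda^3\|f\|\Big).$$
If $n=2$ and $I(f)$ is invariant under translations and phase rotations, then $A^0f=0$ and $\mathcal Rf=0$.

*Proof.* Apply (5) to $\mathcal L$ and $F=I(f)$. The linear part gives $-iEf$. A third derivative of $\Phi_b$ equals $2$ if all sites coincide and the three signs add up to $\sigma_b$. Otherwise it vanishes. So $|S|=3$ gives $\lambda A^+f$.

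For $|S|=1,2$, the polynomial $\partial_S(\Phi_b-R_0\psi_b)$ has mean zero, by phase invariance and the choice of $R_0$. The corresponding term is therefore
$$-i\lambda\sigma_b\,\mathbb E[\partial_S\Phi_b\ G^\circ],\qquad G=\partial_b\partial_{S^c}F,\quad G^\circ=G-\mathbb EG .$$
It vanishes unless $b$ and all $a_j$, $j\in S$, are at one site $x$.

Consider expressions $\mathbb E[\psi_{e_1}\cdots\psi_{e_u}\,\partial_{e_1'}\cdots\partial_{e_v'}G^\circ]$ whose sites are fixed translates of $x$. If $u\ge1$, identity (4) writes such an expression as an absolutely summable combination of expressions of the same kind. Each new one has either a smaller $u$, or a factor $\lambda$ and $u$ increased by two. Iterate until $u=0$ or two new factors $\lambda$ have appeared. This takes a bounded number of steps, and the coefficients do not depend on $F$ or $x$. There are three kinds of resulting terms.

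- Terms with no new factor $\lambda$ replace $\mathbb E[\psi_eG^\circ]$ by $\mathbb E[D_eG]$, and $\mathbb E[\psi_e\psi_{e'}G^\circ]$ by $\mathbb E[D_eD_{e'}G]$. In Fourier variables they are $\lambda A^0f$ and $\lambda A_Vf$ with $V=-i\sigma_1W_2W_3$. Symmetrizing this $V$ gives $V^-$.
- Terms with one new factor have $u=0$. They vanish if $v=0$. Otherwise they are zero or entries of $f$ with two arguments at sites $x+y$ and $x$. Their $\ell^2$ norm in $(x,(a_j)_{j\notin S})$ is at most $\|\Pi_yf\|$.
- Terms with two new factors have $\ell^2$ norm at most $C^n\|f\|$, by Cauchy–Schwarz and Lemma 4.

Lemma 4 converts these bounds into the bound on $\mathcal Rf$.

For quadratic $F$ the terms with $|S|=1$ vanish, because $G^\circ$ is zero or linear. The terms with $|S|=2$ vanish unless $p=2$. For phase invariant $F$ they are then multiples of
$$\mathbb E\big[(\psi_{(x,+)}\partial_{(x,+)}-\psi_{(x,-)}\partial_{(x,-)})F\big].$$
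This is independent of $x$ by translation invariance, and its sum over $x$ is zero by phase invariance. So it vanishes. The same argument for the Gaussian measure with covariance $W$ gives $A^0f=0$. ∎

## 4. The approximate solution

Set
$$N=\lceil\nu/(\log\nu)^2\rceil,\qquad\kappa=\lambda^{-4/N}\le e^{4(\log\nu)^2}.$$
All degrees below are at most $4N+4$. We write
$$X\lesssim Y\ \text{ if }X\le\nu^CY,\qquad X\lessapprox Y\ \text{ if }X\le\nu^{CN}Y .$$
Note that $\nu^{CN}=\lambda^{-o(1)}$. Iterating an estimate with $\lesssim$ up to $2N$ times gives an estimate with $\lessapprox$.

Put $z(\xi)=i\sigma\omega(k)+\lambda^2\Gamma(\xi)$. We treat two cases together.

- **Linear case** (Theorem 1). Fix $k\in\Lambda^*$. Let $n_0=1$ and $f_0(t,\xi)=|\Lambda|^{1/2}\mathbf 1(\xi=(k,+))e^{-tz(\xi)}$. Then $I(f_0(0))=|\Lambda|^{-1/2}\hat\psi(k)$.
- **Quadratic case** (Theorem 2). Normalize $\|\varphi\|_{\mathcal A}\le1$. Let $n_0=2$, $\varphi^t=e^{-\lambda^2t\mathcal C}\varphi$ and $f_0(t)=\iota(\varphi^t)$, where
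$$\iota(\varphi)(\xi_1,\xi_2)=|\Lambda|^{1/2}\mathbf 1(\xi_1+\xi_2=0)\,\varphi(\sigma_1k_1).$$
Then $I(f_0(0))=Q_0(\varphi)$.

In degrees at least three, let $\chi$ be the indicator that $k_i+k_j$ is good for all $i\ne j$. In degrees one and two let $\chi=1$. For $1\le m\le2N$ define symmetric tensors $f_m,h_m$ of degree $n_0+2m$ by $h_0=f_0$, $f_m(0)=h_m(0)=0$, and
$$\partial_tf_m=-Z_mf_m+\lambda A^+f_{m-1},$$
$$\partial_th_m=-Z_mh_m+\lambda\chi(A^+h_{m-1}+A^0h_m),\tag{7}$$
where
$$Z_m=\sum_jz(\xi_j)+\kappa\lambda^2\mathbf 1(m\ge N).$$
Note that $h_m=\chi h_m$. Our approximate solution is $\sum_{m=0}^{2N}I(h_m(t))$. The simpler tensors $f_m$ serve to analyze it.

For a time dependent tensor $u$, let $\tilde u(\alpha)=\int_0^\infty e^{(i\alpha-\eta)t}u(t)\,dt$. Put $r=(\eta+|\alpha-E|)^{-1}$ and
$$\|u\|_*^2=\int_0^\infty e^{-2\eta t}\|u(t)\|^2dt=\int\|\tilde u\|^2\frac{d\alpha}{2\pi},\qquad\|u\|_\sharp^2=\int\|r^{-1/2}\tilde u\|^2\frac{d\alpha}{2\pi}.$$
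Since $\lambda^2r\le1$, we have $\lambda\|u\|_*\le\|u\|_\sharp$. By (2) and $|\Gamma|\le C_0$,
$$|(\zeta+Z_m)^{-1}|\lesssim r\qquad\text{if }\operatorname{Re}\zeta\ge\eta/4,\ \operatorname{Im}\zeta=-\alpha.\tag{8}$$
In both cases there is a tensor $g_0$, independent of $\alpha$, such that
$$|\tilde f_0|\le r\,g_0,\qquad\|g_0\|\le C,\qquad\text{and hence}\quad\lambda\|f_0\|_*\le C.\tag{9}$$
In the quadratic case $E=0$ on the support of $f_0$, and (9) follows by one integration by parts in $t$.

**Lemma 7.** The following operator bounds hold uniformly in $\alpha$ and $y$, for $V\in\{V^-,V^*\}$. They also hold for each single term in the sums defining $A^+,A^0,A_V$, acting on arbitrary tensors.

(a) $\|A^+\|+\|A^0\|+\|r^{1/2}A^+\|+\|A_Vr^{1/2}\|\lesssim1$.

(b) In degrees at least three, $\|r^{1/2}A^0\chi r^{1/2}\|\lesssim\lambda^{\epsilon-1}$ and $\|\Pi_y\chi r^{1/2}\|\lesssim\lambda^{-1/2}$.

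(c) $\|(1-\chi)A^+\chi\|+\|(1-\chi)A^0\chi\|\lesssim\lambda^{1+\epsilon}$.

*Proof.* There are $\lesssim1$ terms, so consider one. Fix the waves on which it does not act, and the sum of those on which it acts. On each such fibre the operator has a bounded kernel with respect to the normalized averages. The same is true of $\Pi_y$. We estimate the Hilbert–Schmidt norm on each fibre.

For (a), the integral of $r$ over a three-wave fibre is at most $C\nu$, by Lemma 3(a). For (b), its integral over a two-wave fibre of total momentum $q$ is at most $2B(q)$, and $\chi$ vanishes on that fibre unless $q$ is good.

For (c), consider the term indexed by $S$. The cutoff on the input forces every output pair disjoint from $S$ to have good momentum. For $A^0$ it also forces $k_S$ to be good. The momentum of every other pair is uniformly distributed on the output fibre. Now apply (3). ∎

**Lemma 8.** For $1\le m\le2N$,
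$$\|f_m\|_\sharp+\|h_m\|_\sharp\lessapprox1,\qquad\|h_m-f_m\|_\sharp\lessapprox\lambda^\epsilon .$$
Moreover $\|f_1\|_\sharp\lesssim1$ and $\|h_{2N}\|_*\lessapprox\lambda$.

*Proof.* By (8) and Lemma 7(b), the finite matrix $\zeta+Z_m-\lambda\chi A^0\chi$ is invertible whenever $\operatorname{Re}\zeta\ge\eta$. So the solutions of (7) grow at exponential rates below $\eta$, and their transforms exist. With $G_m=(\eta-i\alpha+Z_m)^{-1}$,
$$\tilde f_m=\lambda G_mA^+\tilde f_{m-1},\qquad\tilde h_m=\lambda G_m\chi(A^+\tilde h_{m-1}+A^0\tilde h_m).$$
Lemma 7(a) gives $\|f_m\|_\sharp\lesssim\lambda\|f_{m-1}\|_*$. Likewise $\|h_m\|_\sharp\lesssim\lambda\|h_{m-1}\|_*$, because Lemma 7(b) lets us absorb the $A^0$ term at each $\alpha$. Iterate, starting from (9).

Next,
$$\tilde h_m-\tilde f_m=\lambda G_m\big(A^+(\tilde h_{m-1}-\tilde f_{m-1})-(1-\chi)A^+\tilde h_{m-1}+\chi A^0\tilde h_m\big).$$
Lemma 7 and $r^{1/2}\le\lambda^{-1}$ give
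$$\|h_m-f_m\|_\sharp\lesssim\lambda\|h_{m-1}-f_{m-1}\|_*+\lambda^{1+\epsilon}\|h_{m-1}\|_*+\lambda^\epsilon\|h_m\|_\sharp,$$
and we iterate again.

Finally, for $m\ge N$ we also have $|G_m|\le(\kappa\lambda^2)^{-1}$, so $\lambda|G_m|\lesssim\kappa^{-1/2}r^{1/2}$. Therefore
$$\|h_m\|_*\lesssim\kappa^{-1/2}\big(\|h_{m-1}\|_*+\lambda^{\epsilon-1}\|h_m\|_\sharp\big)\lesssim\kappa^{-1/2}\|h_{m-1}\|_* .$$
This gives $\|h_{2N}\|_*\lessapprox\kappa^{-N/2}\lambda^{-1}=\lambda$. ∎

## 5. Merging three waves

**Proposition 9.** Let $V\in\{V^-,V^*\}$ and $1\le m\le2N$, with $m\ge2$ in the quadratic case. Then
$$\Big\|A_Vf_m-\lambda\sum_j\Gamma_V(\xi_j)\,f_{m-1}\Big\|_*\lessapprox\lambda^c.\tag{10}$$
In the quadratic case,
$$\|A^-f_1+\lambda\,\iota(\mathcal C\varphi^t)\|_*\lessapprox\lambda^c.\tag{11}$$

*Proof.* By symmetry it suffices to study one term $A'$ of $A_V$, which merges $\xi_1,\xi_2,\xi_3$ into $\xi=(k,\sigma)$.

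A *history* $\pi$ is a sequence of partitions $\pi_m,\dots,\pi_0$ of $\{1,\dots,n_0+2m\}$. The partition $\pi_m$ consists of singletons. In step $i$, one obtains $\pi_{i-1}$ from $\pi_i$ by joining three blocks, the *children*, into a *parent* $P_i$. Let $\boldsymbol\xi^i=(\xi_X)_{X\in\pi_i}$. Write $E_i,r_i,Z_i,\chi_i$ for the corresponding functions evaluated at $\boldsymbol\xi^i$.

Duhamel's formula gives $f_m=\sum_\pi f_\pi$, where
$$f_\pi=\prod_{i=1}^m(-2\mathrm i\lambda\sigma_{P_i})\ \ f_0(\cdot,\boldsymbol\xi^0)*e^{-tZ_1}*\dots*e^{-tZ_m}.$$
Here $\mathrm i=\sqrt{-1}$ and the convolutions are in time. The term is zero unless all $|\sigma_{P_i}|=1$.

There are $\lessapprox1$ histories. The proof of Lemma 8, with one term of $A^+$ at each step and without $A^0$, gives
$$\|f_\pi\|_\sharp\lessapprox1,\qquad\Big\|f_\pi-f_\pi\prod_i\chi_i\Big\|_\sharp\lessapprox\lambda^\epsilon.\tag{12}$$

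Let $j$ be the largest index for which one of $\{1\},\{2\},\{3\}$ is a child in step $j$. All three are blocks of $\pi_i$ for $i\ge j$. Histories with $j=1$ in the quadratic case are treated in Step 4 and are excluded from Steps 1–3.

**Step 1: only one or two of these singletons are children in step $j$.**

By (12) and Lemma 7(a), we may replace $f_\pi$ by $u=f_\pi\prod_i\chi_i$. By (8) and (9),
$$|\tilde u|\lessapprox\lambda^mg_0(\boldsymbol\xi^0)\prod_{i=0}^mr_i\chi_i .$$
Since $|E_i|\le\nu/2$, the region $|\alpha|>\nu$ contributes $\lessapprox\lambda$ to $\|A'u\|_*$. On $|\alpha|\le\nu$ we use Cauchy–Schwarz, and $\lambda^2r_i\le1$ for $i\ne j-1,j$:
$$|A'\tilde u|^2\lessapprox M_\xi\big[\lambda^2r_jr_{j-1}\chi_j\chi_{j-1}\big]\ M_\xi\Big[g_0^2\prod_{i=0}^mr_i\Big].$$
The last factor has integral $\lessapprox1$ over $|\alpha|\le\nu$ and the output waves. To see this, integrate $r_m,\dots,r_1$ successively by Lemma 3(a), then $r_0$ in $\alpha$, and then $g_0^2$. It remains to prove
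$$M_\xi[r_jr_{j-1}\chi_j\chi_{j-1}]\lesssim\lambda^{-3/2}.\tag{13}$$
Fix the signs. Below, "constant" means independent of $k_1,k_2,k_3$ at fixed sum $k$.

Suppose the children are $\{1\},\{2\},X$. Then
$$E_{j-1}=\sigma_3\omega(k_3)+\sigma_{P_j}\omega(q-k_3)+\text{constant},\qquad q=k+k_X .$$
The constant $q$ is the momentum of the pair $P_j,\{3\}$ of $\pi_{j-1}$. Here $j\ge2$, since in the linear case $\pi_0$ has only one block. So $\chi_{j-1}$ forces $q$ to be good. Averaging $r_j$ over $k_1$ at fixed $k_3$ gives at most $B(k-k_3)$. Cauchy–Schwarz in $k_3$ then bounds the average by
$$\|B\|_{L^2}\big(B(q)/\eta\big)^{1/2}\lesssim\lambda^{-3/2}.$$

Suppose instead the children are $\{1\},X,Y$, where $X$ and $Y$ do not contain $2$ or $3$. Then
$$E_j-E_{j-1}=\sigma_1\omega(k_1)-\sigma_{P_j}\omega(k_1+q)+\text{constant},\qquad q=k_X+k_Y,$$
and $\chi_j$ forces $q$ to be good. We use
$$r_jr_{j-1}\le\frac{r_j+r_{j-1}}{\eta+|E_j-E_{j-1}|}.$$
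Averaging the numerator over $k_2$ at fixed $k_1$ gives at most $2B(k-k_1)$. Cauchy–Schwarz in $k_1$ gives the same bound as before.

This proves (13), and so $\|A'f_\pi\|_*\lessapprox\lambda^{1/4}+\lambda^\epsilon$.

**Step 2: all three singletons are children in step $j$, and $j<m$.**

For $i\ge j$ write $Z_i=z(\xi_1)+z(\xi_2)+z(\xi_3)+Z_i'$, where $Z_i'$ depends only on the other waves. Put
$$\mathcal K(s,\xi)=-2\mathrm i\sigma M_\xi\big[Ve^{-s(z(\xi_1)+z(\xi_2)+z(\xi_3))}\big],$$
$$T(s)=\prod_{i>j}(-2\mathrm i\lambda\sigma_{P_i})\,\big(e^{-tZ_j'}*\dots*e^{-tZ_m'}\big)(s).$$
If $\pi'$ denotes the history $\pi_{j-1},\dots,\pi_0$, then
$$A'f_\pi(t)=\lambda\int_0^t\mathcal K(s,\xi)\,T(s)\,f_{\pi'}(t-s)\,ds.\tag{14}$$

Define $\mathcal K^0$ like $\mathcal K$, but with $M_\xi^\infty$ and without the terms $\lambda^2\Gamma$. Then
$$\int_0^\infty(1+s)^\gamma\|\mathcal K^0(s)\|_\infty ds\le C,\qquad\int_0^\infty e^{-\eta s/4}\|\mathcal K(s)-\mathcal K^0(s)\|_\infty ds\le C\lambda^{2\gamma}.\tag{15}$$
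The first bound is Lemma 1. For the second, at fixed $\lambda$ and $s$ the Riemann sums $M_\xi$ converge to $M_\xi^\infty$ uniformly in $\xi$. By dominated convergence the resulting error is negligible for $L\ge L_0(\lambda)$. Then apply Lemma 2 with $a_0^x=1$ and $a_i^x=e^{-x\Gamma}$.

Let $\|T(s)\|^2$ be the supremum, over the other waves at level $j$, of the integral of $|T(s)|^2$ over their descendants at level $m$. We claim that
$$\|T(s)\|\lessapprox\min(1,\lambda s)\,e^{\eta s/4}.\tag{16}$$
For $\lambda s\le1$ this follows from $|T(s)|\le(2\lambda s)^{m-j}$. In general, let $r_i'$ be defined like $r_i$, using only the other waves. Laplace inversion and (8) give
$$|T(s)|\lessapprox e^{\eta s/4}\int\lambda^{m-j}\prod_{i=j}^mr_i'\,d\alpha .$$
There are at least two factors, so $|\alpha|>\nu$ contributes $O(1)$ to the integral. By Cauchy–Schwarz and $\lambda^2r_i'\le1$, the square of the remaining part is at most $C\nu\int_{|\alpha|\le\nu}\prod_ir_i'\,d\alpha$. Integrate $r_m',\dots,r_{j+1}'$ by Lemma 3(a), and then $r_j'$ in $\alpha$. This proves (16).

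Young's inequality in (14), together with (12), (15) and (16), now gives
$$\|A'f_\pi\|_*\lessapprox\int_0^\infty e^{-\eta s/4}\min(1,\lambda s)\|\mathcal K(s)\|_\infty ds\le C\lambda^\gamma .$$

**Step 3: all three singletons are children in step $m$.**

Formula (14) holds with $T(s)=e^{-sZ_m'}$. After summing over $\pi'$, its transform is
$$\lambda\tilde f_{m-1}\int_0^\infty\mathcal K(s,\xi)e^{is\sigma\omega(k)}e^{-s\zeta}ds,\qquad\zeta=\eta-i\alpha+Z_m'+i\sigma\omega(k).$$
Here $\operatorname{Re}\zeta\ge\eta$ and $|\zeta|\lessapprox1/r_{m-1}$. By (15) and $|e^{-s\zeta}-1|\le2|s\zeta|^\gamma$, the integral differs from $\Gamma_V(\xi)$ by $\lessapprox r_{m-1}^{-\gamma}$. Moreover,
$$\lambda\Big(\int\|r^{-\gamma}\tilde f_{m-1}\|^2d\alpha\Big)^{1/2}\lessapprox\lambda\eta^{\gamma-1/2}\le\lambda^{2\gamma}.$$
For $m\ge2$ this follows from $r^{-\gamma}\le\eta^{\gamma-1/2}r^{-1/2}$ and Lemma 8. For $m=1$ it follows from (9). So these histories give $\lambda\Gamma_V(\xi)f_{m-1}$, up to an admissible error.

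**Step 4: the quadratic case with $j=1$.**

Here $\pi_1=\{\{1\},\{2\},\{3\},X\}$. Fix $\pi_1,\dots,\pi_m$ and sum over the four choices of $\pi_0$, using
$$A^+\iota(\varphi)(\xi_1,\dots,\xi_4)=2i|\Lambda|^{1/2}\,\mathbf 1\Big(\sum_l\xi_l=0\Big)\sum_{l=1}^4\sigma_l\varphi(\sigma_lk_l).$$
Write $\mathsf d\varphi=\sum_{l=1}^3\sigma_l\varphi(\sigma_lk_l)-\sigma\varphi(\sigma k)$. The contribution to $A'f_m(t)$ is
$$2i\lambda|\Lambda|^{1/2}\mathbf 1(\xi+\xi_X=0)\int_0^tT(s)\,M_\xi\big[Ve^{-s\sum_lz(\xi_l)}\,\mathsf d\varphi^{t-s}\big]\,ds .\tag{17}$$
For $m>1$ the factor $T$ obeys (16). For $m=1$ it equals $e^{-sz(-\xi)}$.

As before, dominated convergence lets us replace $M_\xi$ by $M_\xi^\infty$. We have $\varphi^{t-s}=e^{\lambda^2s\mathcal C}\varphi^t$ and $\|\varphi^t\|_{\mathcal A}\le e^{C_0\lambda^2t}$. So Lemma 2 applies to each of the four terms of $\mathsf d\varphi^{t-s}$. It lets us replace $\varphi^{t-s}$ by $\varphi^t$ and drop $\lambda^2\Gamma$ from each $z(\xi_l)$, and also from $z(-\xi)$ if $m=1$. At time $t$ the error has norm $\lessapprox\lambda^{1+2\gamma}e^{3\eta t/4}$. Its $\|\cdot\|_*$ norm is thus $\lessapprox\lambda^{2\gamma}$.

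If $m>1$, Lemma 1 and (16) bound what remains by $\lessapprox\lambda^{1+\gamma}e^{3\eta t/4}$. This completes the proof of (10).

If $m=1$, take $V=V^-$ and extend the integral to $[0,\infty)$. By Lemma 1 this costs at most $C\lambda(1+t)^{-\gamma}e^{C_0\lambda^2t}$, whose $\|\cdot\|_*$ norm is $O(\lambda^{2\gamma})$. Then (17) becomes $\lambda|\Lambda|^{1/2}\mathbf 1(\xi+\xi_X=0)\,Y(\xi)$, where
$$Y(\xi)=2i\int_0^\infty M_\xi^\infty[V^-e^{-is\Omega}\,\mathsf d\varphi^t]\,ds .$$
The two terms of $A^-$ give $Y(\xi)+Y(-\xi)$. Negating all waves changes the signs of $V^-$, $\Omega$ and $\mathsf d\varphi^t$. So this sum is the same integral taken over all $s\in\mathbb R$. The last term of (1) contributes a total derivative in $s$, whose integral vanishes by Lemma 1. The term $-V^*$ gives $-\mathcal C\varphi^t(\sigma k)$. This proves (11). ∎

## 6. High degrees have small weight

The bounds of Lemma 8 lose a factor $\nu^C$ at each level. We now remove these losses by balancing the flow of norm between levels.

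**Proposition 10.** For $1\le m\le2N$ and $0\le t\le\lambda^{-2}\log\nu$,
$$\|f_m(t)\|_W^2\lesssim\exp\big(-\tfrac m2e^{-\eta t/4}\big).$$

*Proof.* Put
$$\mathcal N_m=\|f_m\|_W^2,\qquad\mathcal J_m=2\lambda^2\Big\langle f_m,\sum_j\operatorname{Re}\Gamma(\xi_j)f_m\Big\rangle_W .$$
The degree of $f_m$ is at most $4m$, so $0\le\mathcal J_m\le\frac\eta8m\mathcal N_m$. By (6) and (7),
$$\dot{\mathcal N}_m\le-\mathcal J_m+2\lambda\operatorname{Re}\langle f_{m-1},A^*f_m\rangle_W .$$
On our time interval $e^{\eta t}\lesssim1$. For $m\ge2$, estimate (10), identity (2) and the bound $\lambda\|f_{m-1}\|_*\lessapprox1$ give
$$\dot{\mathcal N}_m\le-\mathcal J_m+\mathcal J_{m-1}+e_m,\qquad\int_0^t|e_m|\lessapprox\lambda^c .$$
For $m=1$ we have $\dot{\mathcal N}_1\le-\mathcal J_1+e_1$, where Lemmas 7(a) and 8 give
$$\int_0^t|e_1|\lesssim\lambda\|f_0\|_*\|f_1\|_\sharp\lesssim1 .$$

Let $y=e^{-\eta t/4}$ and $\Sigma=\sum_{m=1}^{2N}(1+y)^m\mathcal N_m$. Summation by parts gives
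$$\dot\Sigma\le\sum_my(1+y)^{m-1}\Big(-\frac\eta4m\mathcal N_m+(1+y)\mathcal J_m\Big)+2|e_1|+4^N\sum_{m\ge2}|e_m| .$$
Each term of the first sum is nonpositive, because $1+y\le2$. Since $\Sigma(0)=0$, we get $\Sigma(t)\lesssim1$. Finally use $1+y\ge e^{y/2}$. ∎

## 7. Proof of the theorems

Take $c_\theta=(1-\theta)/(32C_0)$ and $0\le t\le T_\lambda$. Then
$$e^{-\eta t/4}\ge\nu^{-(1-\theta)/2},\qquad\int_0^t\|u(s)\|\,ds\lesssim\lambda^{-1}\|u\|_* .\tag{18}$$
Let $F(t)=\sum_{m=0}^{2N}I(h_m(t))$. Differentiating $U_{t-s}F(s)$ in $s$ and using that $U_t$ is an isometry gives
$$\|U_tF(0)-F(t)\|_{L^2}\le\int_0^t\|\mathcal LF-\partial_sF\|_{L^2}\,ds.\tag{19}$$
By Lemma 6 and (7),
$$\mathcal LF-\partial_sF=\sum_{m=0}^{2N}\big(I(u_m)+\mathcal Rh_m\big)+\lambda I(A^+h_{2N})+\kappa\lambda^2\sum_{m=N}^{2N}I(h_m).\tag{20}$$
Here, with $h_{2N+1}=0$,
$$u_m=\lambda(1-\chi)(A^+h_{m-1}+A^0h_m)+\lambda\Big(A^-h_{m+1}+\lambda\sum_j\Gamma(\xi_j)h_m\Big)\qquad(m\ge1).$$
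For $m=0$ we have $u_0=\lambda(A^-h_1+\lambda\Gamma f_0)$ in the linear case, and $u_0=\lambda(A^-h_1+\lambda\iota(\mathcal C\varphi^s))$ in the quadratic case.

Every term of (20) except the last sum has $\|\cdot\|_*$ norm $\lessapprox\lambda^{1+c}$. By Lemma 4, for the terms $I(\cdot)$ it suffices to check this for the tensors.

- The terms with $1-\chi$ are $\lessapprox\lambda\cdot\lambda^{1+\epsilon}\cdot\lambda^{-1}$, by Lemmas 7(c) and 8.
- In the rest of $u_m$, for $m<2N$, replacing $h$ by $f$ costs $\lessapprox\lambda^{1+\epsilon}$, by Lemmas 7(a) and 8. Then Proposition 9 applies.
- The rest of $u_{2N}$, and $\lambda A^+h_{2N}$, are $\lessapprox\lambda^2$, because $\|h_{2N}\|_*\lessapprox\lambda$.
- For $m\ge1$, Lemmas 6 and 7(b) bound $\mathcal Rh_m$ by $\lessapprox\lambda^2\lambda^{-1/2}+\lambda^3\lambda^{-1}$. The term $\mathcal Rh_0$ is $O(\lambda^2)$ in the linear case and zero in the quadratic case.

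By (18), these terms contribute $\lessapprox\lambda^c$ to (19).

For the last sum in (20), Lemmas 4 and 5 give
$$\|I(h_m)\|_{L^2}\le\|f_m\|_W+C^N\big(\|h_m-f_m\|+\lambda^{1/2}\|f_m\|\big).$$
By Lemma 8 and (18), the terms with the factor $C^N$ again contribute $\lessapprox\lambda^c$. To $\|f_m\|_W$ we apply Proposition 10. Altogether,
$$\|U_tF(0)-F(t)\|_{L^2}\le\nu^{CN}\lambda^c+\kappa\nu^C\exp\big(-\tfrac14N\nu^{-(1-\theta)/2}\big).\tag{21}$$
We have $\log\kappa\le4(\log\nu)^2$ and $N\nu^{-(1-\theta)/2}\ge\nu^{(1+\theta)/2}/(\log\nu)^2$. So the right side of (21) is $o(e^{-\nu^\theta})$.

It remains to take a scalar product. By (2), (7) and Lemma 7(a),
$$\frac d{dt}\|h_m\|^2\lesssim\lambda\big(\|h_{m-1}\|^2+\|h_m\|^2\big).$$
Lemma 8 therefore gives $\|h_m(t)\|\lessapprox\lambda^{-1/2}$. Let $g$ be symmetric of degree $n_0$ with $\|g\|\le C$. By Lemma 5, the terms of $F(t)$ with $m\ge1$ have scalar product $\lessapprox\lambda^{1/2}$ with $I(g)$. Hence
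$$\mathbb E\big[\overline{I(g)}\,U_tI(f_0(0))\big]=\langle g,f_0(t)\rangle_W+o(e^{-\nu^\theta}).\tag{22}$$
This holds uniformly for $0\le t\le T_\lambda$, $L\ge L_0(\lambda)$ and, in the linear case, $k\in\Lambda^*$.

In the linear case take $g=f_0(0)$. Then (22) reads
$$e^{i\lambda R_0t}C_L(t,k)=W(k)e^{-it\omega(k)-\lambda^2t\Gamma(k)}+o(e^{-\nu^\theta}).$$
Stationarity gives $C_L(-t,k)=\overline{C_L(t,k)}$, which covers negative times. This proves Theorem 1.

In the quadratic case normalize $\|\varphi'\|_\infty\le1$ and take $g=\iota(\varphi')$. The left side of (22) is $\mathbb E[Q_0(\varphi')Q_t(\varphi)]$, and
$$\langle g,f_0(t)\rangle_W=|\Lambda|^{-1}\sum_{k\in\Lambda^*}W(k)^2\varphi'(k)\varphi^t(k).$$
As $L\to\infty$, this Riemann sum converges to $\int W^2\varphi'\varphi^t\,dk$, uniformly on $[0,T_\lambda]$. This proves Theorem 2. ∎
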